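\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{mathtools,amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\BC}{BC}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Witt}{\mathcal O}
\newcommand*{\Rep}{\mathfrak{Rep}}
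\newcommand*{\Tate}{\widehat{\mathrm H}}
\newcommand*{\av}[1]{\langle#1\rangle}
\newcommand*{\alg}[1]{\mathbf{#1}}

\begin{document}
\title[Base change for cuspidal representations]{Cuspidal
  representations of reductive p-adic groups admit base change in
  almost all prime degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let \(\alg G\) be any connected reductive group over a
  non-Archimedean local field~\(F\).  Let \(E/F\) be unramified, of
  degree prime to the pro-order of \(\alg G(E)\) and to an integer read
  off from the root datum and its Galois action.  Then every
  irreducible cuspidal complex representation of \(\alg G(F)\) has an
  irreducible cuspidal base change to \(\alg G(E)\) satisfying
  Shintani's character identity, and every Galois-invariant irreducible
  cuspidal representation arises in this way.  If the degree is a
  prime~\(\ell\), then Tate cohomology is an equivalence from the
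  Galois-invariant part of the category of smooth representations of
  \(\alg G(E)\) in characteristic~\(\ell\) onto the whole category for
  \(\alg G(F)\).  The residue characteristic is arbitrary.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let \(F\) be a non-Archimedean local field whose residue field has
\(q\) elements and characteristic~\(p\), and let \(\alg G\) be a
non-trivial connected reductive group over~\(F\).  Let \(E/F\) be an
unramified extension of degree~\(n\), and let \(\sigma\) generate its
Galois group.  We write
\[
G=\alg G(E),\qquad H=\alg G(F)=G^\sigma .
\]
Let \(N_{\alg G}\) be the order of the absolute Weyl group times the
order of the finite group through which the absolute Galois group
of~\(F\) acts on the based root datum.  We call \(E/F\) \emph{good} if
\(n\) is prime to \(N_{\alg G}\) and to the pro-order of~\(G\).  For
all primes~\(\ell\) outside a finite set, every cyclic extension of
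\(\ell\)-power degree is good.  Indeed, let
\(\alg G\subseteq\mathrm{GL}_m\), and suppose that \(\ell\) does not
divide \(pN_{\alg G}\prod_{i=1}^m(q^i-1)\).  Then the extension is
unramified, and \(\ell\) does not divide the pro-order of
\(\mathrm{GL}_m(E)\) because \(q^n\equiv q\bmod\ell\).

All representations are smooth.  A \emph{\(\sigma\)-intertwiner} for a
representation~\(\Pi\) of~\(G\) is a linear bijection~\(A\) with
\(A\Pi(g)=\Pi(\sigma g)A\) for \(g\in G\).  If there is one, \(\Pi\) is
called \emph{\(\sigma\)-invariant}.  Langlands functoriality predicts a
base change from representations of~\(H\) to \(\sigma\)-invariant
representations of~\(G\).  It should match the character~\(\Theta_\pi\)
with the twisted character \(\Theta_{\Pi,A}\), the function on regular
elements that represents \(f\mapsto\tr(\Pi(f)A)\).

\begin{theorem}
  \label{the:base_change}
  Let \(E/F\) be good, and let \(\pi\) be an irreducible cuspidal
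  complex representation of~\(H\).
  \begin{enumerate}
  \item Up to isomorphism, there is a unique irreducible cuspidal
    representation \(\Pi=\BC(\pi)\) of~\(G\) that has a
    \(\sigma\)-intertwiner~\(A\) with
    \begin{equation}
      \label{eq:finite_level}
      \tr\bigl(\Pi(h)A\mid\Pi^K\bigr)
      =\tr\bigl(\pi(h^n)\mid\pi^{K\cap H}\bigr)
    \end{equation}
    whenever \(h\in H\) is compact modulo the centre and
    \(K\subseteq G\) is a compact open pro-\(p\) subgroup normalised by
    \(h\) and~\(\sigma\).
  \item Let \(\alg T\subseteq\alg G\) be a maximal \(F\)-torus, let
    \(\delta\in\alg T(E)\), and assume that its norm
    \(\gamma=\delta\,\sigma(\delta)\dotsm\sigma^{n-1}(\delta)\) is
    regular.  Then Shintani's identity holds:
    \begin{equation}
      \label{eq:shintani}
      \Theta_{\Pi,A}(\delta)=\Theta_\pi(\gamma).
    \end{equation}
    The twisted character vanishes on any regular
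    \(\sigma\)-conjugacy class that contains no such~\(\delta\).
  \item Every \(\sigma\)-invariant irreducible cuspidal representation
    of~\(G\) is a base change.  We have \(\BC(\pi)\cong\BC(\pi')\) if
    and only if \(\pi'\cong\pi\otimes\eta\) for an unramified
    character~\(\eta\) with \(\eta^n=1\).
  \end{enumerate}
\end{theorem}

So base change is a bijection if \(\alg G\) is semisimple.  Applying
the theorem to all Levi subgroups gives base change for cuspidal
supports.

\begin{corollary}
  \label{cor:bernstein}
  Let \(E/F\) be good.  The rule
  \((\alg L(F),\rho)\mapsto(\alg L(E),\BC(\rho))\) defines a finite
  morphism from the Bernstein variety of~\(H\) to that of~\(G\), and
  hence a homomorphism from the Bernstein centre of~\(G\) to that
  of~\(H\).  It maps the set of components for~\(H\) bijectively onto
  the set of \(\sigma\)-stable components for~\(G\).  The normalised
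  parabolic inductions of \(\rho\) and \(\BC(\rho)\)
  satisfy~\eqref{eq:shintani}.
\end{corollary}

These results come from a theorem about modular representations, which
covers all representations and not only cuspidal ones.  Let
\(\Rep_R(G)\) be the category of smooth representations on
\(R\)-modules.  For a field~\(k\), let \(\Rep_k(G)^\sigma\) be the full
subcategory of representations whose irreducible subquotients are all
\(\sigma\)-invariant.

\begin{theorem}
  \label{the:equivalence}
  Let \(E/F\) be good of prime degree~\(\ell\), and let
  \(k=\overline{\mathbb F}_\ell\).  Then \(\Rep_k(G)^\sigma\) is a
  direct factor of \(\Rep_k(G)\).  Its objects carry natural
  \(\sigma\)-intertwiners~\(s\) with \(s^\ell=1\), and Tate cohomology
  is an equivalence of categories
  \[
  \Tate^0\colon\Rep_k(G)^\sigma\xrightarrow{\ \sim\ }\Rep_k(H),
  \qquad V\mapsto\ker(s-1)/\im(s-1)^{\ell-1}.
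  \]
  It commutes with parabolic induction and restricts to a bijection
  between the irreducible cuspidal representations on both sides.
\end{theorem}

Base change with character identities goes back to
Shintani~\cite{Shintani}, Langlands~\cite{Langlands} and Arthur and
Clozel~\cite{AC}, who treat general linear groups.  For other groups
over fields of characteristic zero, twisted endoscopy lifts stable
virtual characters to virtual twisted characters~\cite{MW}; it does not
say that irreducible representations lift to irreducible ones.
Treumann and Venkatesh~\cite{TV} proposed that Tate cohomology realises
functoriality modulo~\(\ell\).  This has been worked out for general
linear groups in~\cite{Ronchetti,DN}.  For general groups over function
fields, Feng~\cite{Feng} uses it to obtain base change modulo~\(\ell\)
in the sense of matching semisimple parameters; see also~\cite{BFHKT}.
To our knowledge, neither Theorem~\ref{the:base_change} nor
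Theorem~\ref{the:equivalence} was known for general~\(\alg G\).  Our
proofs are local and use no construction of cuspidal representations.
They therefore apply to wildly ramified groups and to exceptional
groups with small~\(p\), which lie outside the range of the exhaustion
theorem in~\cite{Fintzen}.

We do not treat extensions that are not good; in particular, ramified
extensions are left out.  Nor do we prove~\eqref{eq:shintani} for the
individual constituents of a reducible induced complex representation.

The model for our argument is Glauberman's correspondence for coprime
actions on finite groups~\cite{Glauberman}.  The projectivity theorems
of Meyer~\cite{Meyer} take the place of Maschke's Theorem.
Section~\ref{sec:tate} collects what we need about coprime actions and
Tate cohomology.  Section~\ref{sec:modular} proves
Theorem~\ref{the:equivalence}.  Section~\ref{sec:complex} lifts its
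cuspidal part to characteristic zero and proves
Theorem~\ref{the:base_change} and Corollary~\ref{cor:bernstein}.

\section{Coprime actions and Tate cohomology}
\label{sec:tate}

From now on, \(E/F\) is good.  This property passes to Levi subgroups
of parabolic \(F\)-subgroups, and to both steps of a tower
\(F\subseteq E'\subseteq E\).

We shall use two consequences of the Schur--Zassenhaus Theorem.  Let
\(U\) be a \(\sigma\)-stable profinite group of pro-order prime
to~\(n\).  First, every \(\sigma\)-stable coset of~\(U\) contains a
\(\sigma\)-fixed point.  Secondly, every element of
\(U\sigma\subseteq U\rtimes\langle\sigma\rangle\) is \(U\)-conjugate to
\(h\sigma\) for some \(h\in U^\sigma\).  To see the latter, write the
element as a commuting product of a part of order~\(n\) and a part of
pro-order prime to~\(n\), and conjugate the first part to~\(\sigma\).

Fix a uniformiser~\(\varpi\) of~\(F\), a maximal \(F\)-split
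torus~\(\alg S\) and a minimal parabolic \(F\)-subgroup containing it.
For a standard Levi subgroup~\(\alg L\), let \(L=\alg L(E)\).  Let
\({}^0L\) be the common kernel of its unramified characters, let
\(\alg A_L\) be the maximal \(F\)-split central torus of~\(\alg L\),
and put
\[
\Lambda_L=L/{}^0L,\qquad
Z_L=\{\lambda(\varpi)\mid\lambda\in X_*(\alg A_L)\},\qquad
\bar L=L/Z_L .
\]
We abbreviate \(Z=Z_G\) and \(\bar H=H/Z\).

\begin{lemma}
  \label{lem:structure}
  \leavevmode
  \begin{enumerate}
  \item A character or cocharacter of an \(F\)-torus in~\(\alg G\) is
    defined over~\(F\) once it is defined over~\(E\).
  \item The torus~\(\alg S\) is maximal \(E\)-split.  So \(G\)
    and~\(H\) have the same standard parabolic subgroups and the same
    relative Weyl group.  The apartment of~\(\alg S\) in the reduced
    building of~\(G\) is fixed pointwise by~\(\sigma\).
  \item We have \(\Lambda_L=L^\sigma/{}^0(L^\sigma)\), and \(Z_L\)
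    embeds in~\(\Lambda_L\) with finite index prime to~\(n\).  The
    group~\(\bar L\) has compact centre and pro-order prime to~\(n\),
    and \(\bar L^\sigma=L^\sigma/Z_L\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  The absolute Galois group of~\(F\) acts on the characters of a
  maximal \(F\)-torus through a group of order
  dividing~\(N_{\alg G}\).  A subgroup of index~\(n\) has the same
  image.  This gives~(1).

  Let \(\alg M\) be the centraliser of~\(\alg S\).  Its adjoint group
  is anisotropic, so it is a product of Weil restrictions
  \(\operatorname{Res}_{F'/F}\mathrm{PGL}_1(D)\) for central division
  algebras \(D/F'\) (see~\cite{BT}).  Both \([F':F]\) and the degree
  of~\(D\) divide~\(N_{\alg G}\).  Hence these groups stay anisotropic
  over~\(E\).  Together with~(1), this shows that \(\alg S\) is maximal
  \(E\)-split.  On its apartment, \(\sigma\) is a translation of finite
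  order, that is, the identity.

  By~(1), \(\alg L\) has the same rational characters over \(E\)
  and~\(F\).  So \(\sigma\) acts trivially on~\(\Lambda_L\), and
  \({}^0L\cap H={}^0(L^\sigma)\).  Each coset of the compact
  group~\({}^0M\) in~\(M\) is \(\sigma\)-stable and therefore
  meets~\(H\).  Since \(L={}^0L\cdot M\), we get
  \(L={}^0L\cdot L^\sigma\).  Extend a character~\(\chi\)
  of~\(\alg A_L\) to a maximal \(F\)-torus of~\(\alg L\), and sum the
  extension over the group generated by the Galois action and the Weyl
  group of~\(\alg L\).  This shows that \(N_{\alg G}\cdot\chi\) extends
  to a rational character of~\(\alg L\).  Thus \(N_{\alg G}\) kills
  \(\Lambda_L/Z_L\).  The group~\(\bar L\) contains~\({}^0L\) as a
  normal subgroup with this quotient, so its centre is compact and its
  pro-order is prime to~\(n\).  The last claim holds because
  \(H^1(\langle\sigma\rangle,Z_L)=\Hom(\Z/n,Z_L)=0\).
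\end{proof}

We identify the unramified characters of \(L\) and~\(L^\sigma\) by
restriction.  A \emph{cuspidal pair} \((L,\rho)\) consists of a
standard Levi subgroup and an irreducible cuspidal representation of
it.  Two pairs are in the same \emph{inertial class} if they are
conjugate up to an unramified twist.

\begin{lemma}
  \label{lem:inertial}
  Over \(\C\) or \(\overline{\mathbb F}_\ell\), the inertial class of
  \((L,\rho)\) is \(\sigma\)-stable if and only if \(\rho\) is
  \(\sigma\)-invariant.
\end{lemma}

\begin{proof}
  Let \(\rho^\sigma\cong w\rho\otimes\chi\) with \(\chi\) unramified
  and \(w\) in the relative Weyl group, normalising~\(L\).  The
  order~\(m\) of~\(w\) is prime to~\(n\), and \(w\) has a
  representative in~\(H\).  So \(\rho^{\sigma^m}\cong\rho\otimes\chi'\)
  with \(\chi'\) unramified.  Comparing the actions of~\(Z_L\) gives
  \(\chi'|_{Z_L}=1\), so the order~\(m'\) of~\(\chi'\) is prime
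  to~\(n\).  Now \(\sigma^{mm'}\) fixes~\(\rho\) and generates
  \(\langle\sigma\rangle\).  The converse is clear.
\end{proof}

For the rest of this section, let \(n=\ell\) be prime and
\(k=\overline{\mathbb F}_\ell\).

\begin{definition}
  A \emph{\(\sigma\)-structure} on \(V\in\Rep_k(G)\) is a
  \(\sigma\)-intertwiner~\(s\) with \(s^\ell=1\).  Its \emph{Tate
  cohomology} consists of the smooth representations
  \[
  \Tate^0V=\ker(s-1)/\im(s-1)^{\ell-1},\qquad
  \Tate^1V=\ker(s-1)^{\ell-1}/\im(s-1)
  \]
  of~\(H\).
\end{definition}

Irreducible representations over~\(k\) are admissible
\cite[II.2.8]{Vigneras}.  By Schur's Lemma, a \(\sigma\)-invariant
irreducible representation has exactly one \(\sigma\)-structure.  Tate
cohomology commutes with filtered colimits, turns short exact sequences
into exact hexagons, and vanishes on free
\(k[\langle\sigma\rangle]\)-modules.  A \emph{transfer}
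\(\sum_{j=0}^{\ell-1}s^j\varphi s^{-j}\) of a linear map~\(\varphi\)
induces zero on Tate cohomology.

Let \(\av U\) denote averaging over a compact pro-\(p\)
subgroup~\(U\).  In Sections \ref{sec:tate} and~\ref{sec:modular},
parabolic induction and restriction are not normalised.  The following
lemma is in substance due to Treumann and Venkatesh~\cite{TV}; for
Jacquet modules, compare~\cite{DN}.

\begin{lemma}
  \label{lem:tate}
  Let \(V\in\Rep_k(G)\) have a \(\sigma\)-structure, and let
  \(i\in\{0,1\}\).
  \begin{enumerate}
  \item Let \(K\) be a \(\sigma\)-stable compact open pro-\(p\)
    subgroup, and let \(a\colon G/K\to k\) be a \(\sigma\)-invariant
    function with finite support.  Then the maps
    \[
    \sum_{g\in G/K}a(gK)\,g,\qquad \sum_{h\in H/K^\sigma}a(hK)\,h
    \]
    from \(V^K\) to~\(V\) induce the same map on~\(\Tate^i\).  This
    also holds with \(\bar G\) and \(\bar H\) in place of \(G\)
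    and~\(H\).
  \item For a \(\sigma\)-stable compact pro-\(p\) subgroup~\(U\), the
    operator \(\av U\) induces \(\av{U^\sigma}\) on \(\Tate^iV\).  Thus
    \(\Tate^i(V^U)=(\Tate^iV)^{U^\sigma}\).
  \item Let \(P=LN\) be a standard parabolic subgroup, and let
    \(W\in\Rep_k(L)\) have a \(\sigma\)-structure.  The projection
    \(V\to V_N\) and the evaluation map \(\Ind_P^GW\to W\) induce
    isomorphisms
    \[
    (\Tate^iV)_{N^\sigma}\cong\Tate^i(V_N),\qquad
    \Tate^i(\Ind_P^GW)\cong\Ind_{P^\sigma}^H\Tate^iW .
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have \((G/K)^\sigma=H/K^\sigma\), and each free
  \(\langle\sigma\rangle\)-orbit in \(G/K\) contributes a transfer.
  This proves~(1).  For~(2), apply~(1) to the action of~\(\av U\)
  on~\(V^K\), for arbitrarily small~\(K\).  The fixed points in
  \(U/(U\cap K)\) are \(U^\sigma/(U\cap K)^\sigma\), so the two
  normalising factors agree in~\(k\).

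  Write \(N\) as an increasing union of \(\sigma\)-stable compact open
  subgroups~\(N_j\).  Then \(V_N\) is the colimit of the spaces
  \(V^{N_j}\) along the maps \(\av{N_{j+1}}\).  So the first
  isomorphism in~(3) follows from~(2).  The fixed point set
  of~\(\sigma\) in \(P\backslash G\) is \(P^\sigma\backslash H\).
  Restriction of functions is a surjection
  \(\Ind_P^GW\to\Ind_{P^\sigma}^HW\).  A function in its kernel is
  supported over a \(\sigma\)-stable compact open subset of
  \(P\backslash G\) on which \(\sigma\) acts freely.  Such a subset has
  a compact open fundamental domain.  Hence the kernel is a filtered
  union of free \(k[\langle\sigma\rangle]\)-modules and has no Tate
  cohomology.  Finally, the exact functor \(\Ind_{P^\sigma}^H\)
  commutes with~\(\Tate^i\).
\end{proof}

\section{Base change for modular representations}
\label{sec:modular}

In this section, \(n=\ell\) is prime, \(k=\overline{\mathbb F}_\ell\),
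and \(\Witt\) is the ring of Witt vectors of~\(k\).  We fix an
embedding \(\Witt\subseteq\C\).  We need the following results of
Meyer.  They apply to \(G\), to~\(H\) and to their Levi subgroups.

\begin{theorem}[{\cite[Theorems 1.1 and 3.14, Corollary 3.12, Lemma 3.8]{Meyer}}]
  \label{the:meyer}
  \leavevmode
  \begin{enumerate}
  \item Over any \(\Z[1/p]\)-algebra, a surjection onto a cuspidal
    representation splits provided it splits over each subgroup that is
    compact modulo the centre.
  \item Over \(k\) or~\(\C\), cuspidal representations are projective
    over~\({}^0G\), and a direct sum of representations induced from
    proper parabolic subgroups has no non-zero cuspidal subquotient.
  \item Let \(U_c^e\) be the Schneider--Stuhler subgroups attached to
    the facets~\(c\) of the reduced building.  If \(V\) is cuspidal and
    finitely generated and \(e\) is large, then
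    \(v=\sum_c(-1)^{\dim c}\av{U_c^e}v\) for all \(v\in V\), and only
    finitely many terms are non-zero.
  \end{enumerate}
\end{theorem}

Let \(R\) be \(k\), \(\Witt\) or~\(\C\).  We may average over any
compact subgroup of~\(\bar G\) with coefficients in~\(R\).  So~(1)
shows that an \(R\)-free cuspidal representation of~\(\bar G\) is
projective in \(\Rep_R(\bar G)\).  In particular, cuspidal
representations of~\(\bar G\) over \(k\) and~\(\C\) are semisimple.

We also use second adjointness: over any \(\Z[1/p]\)-algebra,
\(\Ind_P^G\) has a right adjoint, namely the Jacquet functor for the
opposite parabolic subgroup twisted by a modulus character
\cite[Corollary~1.3]{DHKM}.

Section~\ref{sec:lifting} lifts cuspidal representations to~\(\Witt\).
Section~\ref{sec:cuspidal} shows that their Tate cohomology is
irreducible.  Section~\ref{sec:equivalence} proves
Theorem~\ref{the:equivalence}.

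\subsection{Cuspidal representations lift to characteristic zero}
\label{sec:lifting}

\begin{proposition}
  \label{pro:lifting}
  An irreducible cuspidal \(k\)-representation~\(\rho\) of~\(\bar G\)
  is the reduction of an admissible, \(\Witt\)-free, cuspidal
  representation~\(\tilde\rho\), which is unique up to isomorphism.
  The map \(\rho\mapsto\tilde\rho\otimes_\Witt\C\) is a bijection onto
  the irreducible cuspidal complex representations of~\(\bar G\).  For
  a compact open pro-\(p\) subgroup~\(K\), the map
  \begin{equation}
    \label{eq:evaluation}
    \Witt[\bar G/K]\to\Hom_\Witt(\tilde\rho^K,\tilde\rho),\qquad
    gK\mapsto(v\mapsto gv),
  \end{equation}
  is surjective, and its kernel has a unique \(\bar G\)-invariant
  complement.
\end{proposition}

\begin{proof}
  Let \(X=\Witt[\bar G/K]\).  Let \(Y'\subseteq X\) be the sum of the
  images of the counits of second adjointness for all proper standard
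  parabolic subgroups, and put \(Y=X/Y'\).  The right adjoint functors
  are exact and turn the counits into surjections, so \(Y\) is
  cuspidal.  Being finitely generated, it is admissible, by
  \cite[Proposition~3.2]{Meyer}.  The \(\ell\)-torsion of~\(Y\) is
  cuspidal and embeds in \(Y'/\ell Y'\).  The latter is a quotient of a
  sum of properly induced representations.  Hence \(Y\) is
  torsion-free by Theorem~\ref{the:meyer}(2).  For a decreasing basis
  \((K_j)\) of open pro-\(p\) subgroups, each \(Y^{K_j}\) is finite
  free and a summand of the next.  So \(Y\) is free, hence projective,
  and \(X\cong Y\oplus Y'\).  Moreover, \(Y/\ell Y\) and
  \(Y\otimes\C\) are the cuspidal parts of \(k[\bar G/K]\) and
  \(\C[\bar G/K]\).  There are no non-zero maps between \(Y\)
  and~\(Y'\) in either direction, because there are none over~\(\C\).

  The algebra \(\End_{\bar G}(Y)\) is finite free over~\(\Witt\).  By
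  projectivity, its reduction is \(\End_{\bar G}(Y/\ell Y)\).  This is
  a product of matrix algebras over~\(k\), one for each~\(\rho\) with
  \(\rho^K\neq0\).  Lifting matrix units decomposes~\(Y\) as a finite
  direct sum of lifts~\(\tilde\rho\) with
  \(\End_{\bar G}(\tilde\rho)=\Witt\), and without non-zero maps
  between the lifts of different~\(\rho\).  Since \(Y\otimes\C\) is
  semisimple, the representations \(\tilde\rho\otimes\C\) are
  irreducible and distinct, and they exhaust the irreducible cuspidal
  representations with a non-zero \(K\)-fixed vector.  As
  \(\tilde\rho^K=\Hom_{\bar G}(X,\tilde\rho)\), the
  map~\eqref{eq:evaluation} is the projection onto the
  \(\tilde\rho\)-isotypic summand of~\(X\).  Finally, by projectivity
  the identity of~\(\rho\) lifts to a map between any two lifts.  This
  map is bijective by Nakayama's Lemma, applied to the \(K_j\)-fixed
  vectors.
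\end{proof}

Let \(\rho\) and two compact open pro-\(p\) subgroups \(K,K'\) be
invariant under a Galois automorphism.  The complement in
Proposition~\ref{pro:lifting} is then invariant as well, because it is
unique.  Taking \(K\)-fixed vectors shows that
\begin{equation}
  \label{eq:summand}
  \Hom_\Witt(\tilde\rho^{K'},\tilde\rho^K)
  \text{ is an equivariant direct summand of }
  \Witt[K\backslash\bar G/K'] .
\end{equation}
The automorphism acts on the left by conjugation with an intertwiner,
and on the right by permuting double cosets.  The decomposition is also
equivariant for left multiplication by the normaliser of~\(K\).

\subsection{Tate cohomology of cuspidal representations}
\label{sec:cuspidal}

\begin{lemma}
  \label{lem:dimension}
  Let \(\rho\) be an irreducible cuspidal \(k\)-representation
  of~\(\bar G\).  There is a \(\sigma\)-stable compact open pro-\(p\)
  subgroup~\(K\) such that \(\ell\nmid\dim\rho^K\).
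\end{lemma}

\begin{proof}
  Choose a \(k\)-valued Haar measure on~\(\bar G\).  All compact open
  subgroups have non-zero volume.  For a finite-rank operator
  \(\varphi\in\rho\otimes\rho^\vee\), the integral
  \(I(\varphi)=\int_{\bar G}g\varphi g^{-1}\,\mathrm dg\) is a finite
  sum on each vector because \(\rho\) is cuspidal.  It is a scalar by
  Schur's Lemma.  Thus \(I\) is an invariant linear form on
  \(\rho\otimes\rho^\vee\), hence a multiple of the trace.  For a
  facet~\(c\) with stabiliser \(\bar G_c\), we have
  \[
  I\bigl(\av{U_c^e}\bigr)
  =\vol(\bar G_c)\sum_{c'\in Gc}\av{U_{c'}^e}.
  \]
  By Theorem~\ref{the:meyer}(3), this is non-zero for some \(c\)
  and~\(e\).  So the trace of \(\av{U_c^e}\) is non-zero in~\(k\).  We
  may move~\(c\) into the apartment of~\(\alg S\).  Then \(K=U_c^e\) is
  \(\sigma\)-stable by Lemma~\ref{lem:structure}.
\end{proof}

\begin{proposition}
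  \label{pro:cuspidal}
  Let \(\rho\) and~\(\rho'\) be \(\sigma\)-invariant irreducible
  cuspidal \(k\)-representations of~\(G\), and let \(i\in\{0,1\}\).
  \begin{enumerate}
  \item The representation \(\Tate^i\rho\) is irreducible and cuspidal.
  \item If \(\Tate^i\rho\cong\Tate^i\rho'\), then \(\rho\cong\rho'\).
  \item For \(\sigma\)-stable compact open pro-\(p\) subgroups
    \(K,K'\), the canonical map
    \[
    \Tate^0\Hom_k(\rho^{K'},\rho^K)\to
    \Hom_k\bigl(\Tate^0(\rho^{K'}),\Tate^0(\rho^K)\bigr)
    \]
    is bijective.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Tate cohomology commutes with unramified twists and preserves the
  character by which \(Z\) acts.  So we may assume that \(Z\) acts
  trivially.  Let \(J_r\) be the Jordan block of size \(r\le\ell\),
  viewed as a \(k[\langle\sigma\rangle]\)-module.
  By~\eqref{eq:summand}, only \(J_1\) and~\(J_\ell\) occur in
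  \(\End_k(\rho^K)\).  But \(J_r\otimes J_r\) has a summand~\(J_3\) if
  \(2\le r\le\ell-2\), and \(J_1\otimes J_{\ell-1}=J_{\ell-1}\).  Hence
  \begin{equation}
    \label{eq:jordan}
    \rho^K\cong J^{\oplus d(K)}\oplus(\text{a free module}),\qquad
    J\in\{J_1,J_{\ell-1}\}.
  \end{equation}
  The same~\(J\) works for all~\(K\), because \(\rho^K\) is a summand
  of \(\rho^{K''}\) for \(K''\subseteq K\).  The spaces \(\Tate^iJ\)
  and \(\Tate^0\End_k(J)\) are one-dimensional, and the latter is
  spanned by the identity.  This gives~(3).

  By Lemma~\ref{lem:dimension}, \(d(K)\neq0\) for small~\(K\).
  By~\eqref{eq:jordan}, every endomorphism of
  \(\Tate^i(\rho^K)=(\Tate^i\rho)^{K^\sigma}\) is induced by a
  \(\sigma\)-invariant endomorphism of~\(\rho^K\).
  By~\eqref{eq:summand}, the latter comes from a \(\sigma\)-invariant
  function on \(K\backslash\bar G/K\).  So Lemma~\ref{lem:tate}(1)
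  shows that every endomorphism of \((\Tate^i\rho)^{K^\sigma}\) is the
  restriction of an element of the group ring~\(k[H]\).  The
  groups~\(K^\sigma\) form a neighbourhood basis in~\(H\), so
  \(\Tate^i\rho\) is irreducible.  It is cuspidal by
  Lemma~\ref{lem:tate}(3).

  Let \(\rho'\not\cong\rho\), and choose~\(K\) with \(d(K)\neq0\).  The
  element of the summand~\eqref{eq:summand} that corresponds to the
  identity is \(\sigma\)-invariant.  It acts as~\(1\) on~\(\rho^K\) and
  as~\(0\) on~\(\rho'^K\).  By Lemma~\ref{lem:tate}(1), some element
  of~\(k[H]\) acts as~\(1\) on \((\Tate^i\rho)^{K^\sigma}\neq0\) and
  as~\(0\) on \((\Tate^i\rho')^{K^\sigma}\).  This proves~(2).
\end{proof}

For finite groups of order prime to~\(\ell\), it is now easy to see
that every irreducible representation of the fixed point group occurs.
Here we must still rule out that a cuspidal representation of~\(H\)
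comes only from non-cuspidal representations of~\(G\).  This is why we
need to understand the whole category.

\subsection{The equivalence of categories}
\label{sec:equivalence}

For a cuspidal pair \((L,\rho)\) over~\(k\), with standard parabolic
subgroup \(P=LN\), define
\[
\rho_\Lambda=\rho\otimes k[\Lambda_L],\qquad
Q_\rho=\Ind_P^G\rho_\Lambda .
\]
The representation~\(\rho_\Lambda\) is compactly induced from
\(\rho|_{{}^0L}\).  So it is finitely generated and projective by
Theorem~\ref{the:meyer}(2).  Second adjointness shows that \(Q_\rho\)
is finitely generated and projective as well.  Every \(V\neq0\)
receives a non-zero map from some~\(Q_\rho\): take a minimal~\(L\) for
which the opposite Jacquet module of~\(V\) is non-zero, and an
irreducible subquotient~\(\rho\) of that module.

Let \((L',\rho')\) be another cuspidal pair, with standard parabolic
subgroup \(L'N'\).  Frobenius reciprocity gives
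\begin{equation}
  \label{eq:frobenius}
  \Hom_G(Q_\rho,Q_{\rho'})
  =\Hom_{L'}\bigl((Q_\rho)_{N'},\rho'_\Lambda\bigr).
\end{equation}
The Geometric Lemma (see \cite[II.2]{Vigneras}) provides a finite
\(k[\Lambda_L]\)-linear filtration on \((Q_\rho)_{N'}\).  If \(L\)
and~\(L'\) are not conjugate, its subquotients are properly induced or
zero, so~\eqref{eq:frobenius} vanishes by Theorem~\ref{the:meyer}(2).
If they are conjugate, the subquotients are unramified twists of
\(w(\rho_\Lambda)\), one for each coset \(wL\) with \(wLw^{-1}=L'\).
Thus~\eqref{eq:frobenius} vanishes unless the pairs are in the same
inertial class.  Hence \(\Rep_k(G)\) is the product, over the inertial
classes, of the subcategories generated by the
corresponding~\(Q_\rho\).  We call these factors \emph{components}.
All this applies to~\(H\) and to Levi subgroups, too.

\begin{lemma}
  \label{lem:extension}
  Let \(\mathcal C\) be a direct factor of \(\Rep_k(G)\), and let
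  \(\mathcal Q\) be a generating set of finitely generated projective
  objects of~\(\mathcal C\).  Suppose that these objects have
  \(\sigma\)-structures that commute with all \(G\)-maps between them.
  For \(i=0,1\), suppose that \(\Tate^i\) is fully faithful
  on~\(\mathcal Q\) and maps it to a generating set of finitely
  generated projective objects of a direct factor~\(\mathcal C_i\) of
  \(\Rep_k(H)\).  Then the \(\sigma\)-structures extend uniquely to a
  natural \(\sigma\)-structure on~\(\mathcal C\), and
  \(\Tate^i\colon\mathcal C\to\mathcal C_i\) is an equivalence.
\end{lemma}

\begin{proof}
  Present \(V\in\mathcal C\) as the cokernel of a map between direct
  sums of objects of~\(\mathcal Q\).  The \(\sigma\)-structure descends
  to~\(V\).  Any map in~\(\mathcal C\) lifts to presentations, so the
  result is natural and independent of choices.

  By Morita theory, there is an equivalence
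  \(\Psi^i\colon\mathcal C\to\mathcal C_i\) that agrees
  with~\(\Tate^i\) on projective objects.  Since \(\Psi^i\) is right
  exact, there is a natural transformation \(\Psi^i\to\Tate^i\)
  extending this identification.  Every~\(V\) has finite projective
  dimension.  Indeed, its tensor product with the cellular chain
  complex of the extended building is a finite resolution by
  representations compactly induced from compact open subgroups, and
  these are projective because \(\ell\) is prime to the pro-order.

  We show by induction on the projective dimension that
  \(\Psi^iV\to\Tate^iV\) is invertible for both~\(i\).  Take an exact
  sequence \(0\to V'\to Q\to V\to0\) with \(Q\) projective and \(V'\)
  of smaller projective dimension.  The maps
  \(\Tate^iV'\to\Tate^iQ\) agree with \(\Psi^iV'\to\Psi^iQ\), so they
  are injective.  Hence the exact hexagon breaks into two short exact
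  sequences, and these give \(\Tate^iV\cong\Psi^iV\).
\end{proof}

Let \(u\) be the natural \(\sigma\)-structure on \(V\in\mathcal C\),
and let \(s\) be any other.  Then \(\theta=su^{-1}\) is a \(G\)-map,
so it commutes with~\(u\).  Therefore
\begin{equation}
  \label{eq:unipotent}
  (\theta-1)^\ell=\theta^\ell-1=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:equivalence}]
  We apply Lemma~\ref{lem:extension} first to Levi subgroups and then
  to~\(G\).  After that, we show that no component of \(\Rep_k(H)\) is
  missed.

  Let \(\rho,\rho'\) be \(\sigma\)-invariant irreducible cuspidal
  representations of a standard Levi subgroup~\(L\).  Give
  \(\rho_\Lambda\) the \(\sigma\)-structure \(s\otimes1\).  Then
  \(\Tate^i(\rho_\Lambda)=(\Tate^i\rho)_\Lambda\) by
  Lemma~\ref{lem:structure}(3).  The group~\(\Lambda_L\) acts on the
  finite-dimensional space \(\Hom_{{}^0L}(\rho,\rho')\).  This action
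  is diagonalisable because \(Z_L\) acts by scalars and has index prime
  to~\(\ell\).  So
  \[
  \Hom_L(\rho_\Lambda,\rho'_\Lambda)
  =\Hom_{{}^0L}(\rho,\rho')\otimes k[\Lambda_L]
  =\bigoplus_\chi\Hom_L(\rho\otimes\chi,\rho')\otimes k[\Lambda_L],
  \]
  where \(\chi\) runs through the unramified characters.  The same
  formula holds for~\(L^\sigma\).  An isomorphism
  \(\rho\otimes\chi\to\rho'\) respects the \(\sigma\)-structures
  because these are unique.  Proposition~\ref{pro:cuspidal} shows that
  \(\Tate^i\) maps \(\Hom_L(\rho\otimes\chi,\rho')\) bijectively onto
  \(\Hom_{L^\sigma}(\Tate^i\rho\otimes\chi,\Tate^i\rho')\).  Thus
  Lemma~\ref{lem:extension} applies to the product~\(\mathcal C_L\) of
  the \(\sigma\)-stable cuspidal components of \(\Rep_k(L)\).  It has a
  natural \(\sigma\)-structure, for which \(\Tate^i\) is fully
  faithful.

  Now let \(\mathcal C\) be the product of all \(\sigma\)-stable
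  components of \(\Rep_k(G)\).  By Lemma~\ref{lem:inertial}, it is
  generated by the~\(Q_\rho\) with \(\sigma\)-invariant~\(\rho\).  We
  give these the induced \(\sigma\)-structures.
  Lemma~\ref{lem:tate}(3) yields
  \(\Tate^iQ_\rho=Q_{\Tate^i\rho}\).  The pairs
  \((L^\sigma,\Tate^i\rho)\) form a union of inertial classes, so these
  objects generate a direct factor~\(\mathcal C_i\) of \(\Rep_k(H)\).
  We must check that all maps in~\eqref{eq:frobenius} respect the
  \(\sigma\)-structures and that \(\Tate^i\) is bijective on them.  If
  \(L\) and~\(L'\) are not conjugate, then there are no non-zero maps
  for either \(G\) or~\(H\).  So let them be conjugate.  Then
  \(X=(Q_\rho)_{N'}\) belongs to~\(\mathcal C_{L'}\).

  We claim that the \(\sigma\)-structure~\(s\) that \(X\) inherits
  from~\(Q_\rho\) is the natural one,~\(u\).  Both commute with
  \(k[\Lambda_L]\), the first by construction and the second by
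  naturality.  So \(\theta=su^{-1}\) is \(k[\Lambda_L]\)-linear.  The
  filtration from the Geometric Lemma shows that \(X\) is torsion-free
  over \(k[\Lambda_L]\).  Over the fraction field~\(\mathcal K\) of
  this ring, its subquotients become absolutely irreducible.  The
  group~\(Z_{L'}\) acts on them by distinct characters, because
  distinct cosets~\(wL\) induce distinct maps \(Z_{L'}\to\Lambda_L\).
  So the endomorphism ring of \(X\otimes_{k[\Lambda_L]}\mathcal K\) is
  a product of fields.  Now~\eqref{eq:unipotent} forces \(\theta=1\),
  which proves the claim.

  Consequently, all maps in~\eqref{eq:frobenius} respect the
  \(\sigma\)-structures, and \(\Tate^i\) identifies
  \(\Hom_{L'}(X,\rho'_\Lambda)\) with
  \(\Hom_{L'^\sigma}(\Tate^iX,\Tate^i\rho'_\Lambda)\).  The
  isomorphisms in Lemma~\ref{lem:tate}(3) are induced by the maps that
  define Frobenius reciprocity.  Hence \(\Tate^i\) is fully faithful on
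  the~\(Q_\rho\).  By Lemma~\ref{lem:extension}, \(\mathcal C\) has a
  natural \(\sigma\)-structure and
  \(\Tate^0\colon\mathcal C\to\mathcal C_0\) is an equivalence.  In
  particular, all irreducible objects of~\(\mathcal C\) are
  \(\sigma\)-invariant.  Those in the other components are not, so
  \(\mathcal C=\Rep_k(G)^\sigma\).

  Next we prove \(\mathcal C_0=\Rep_k(H)\).  Let \(K\) be a
  \(\sigma\)-stable compact open pro-\(p\) subgroup, and give
  \(k[G/K]\) the \(\sigma\)-structure~\(s\) that permutes the cosets.
  Write \(k[G/K]=V\oplus V'\), where \(V\) is the part
  in~\(\mathcal C\).  The components of~\(V'\) are permuted freely
  by~\(s\), so \(\Tate^0V'=0\).  By~\eqref{eq:unipotent}, the kernels
  of the powers of \(su^{-1}-1\) form a finite filtration of~\(V\), and
  \(s=u\) on its subquotients.  The functor~\(\Tate^0\) is half exact,
  and \(\mathcal C_0\) is closed under subquotients and extensions.  So
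  \[
  k[H/K^\sigma]=\Tate^0(k[G/K],s)=\Tate^0(V,s)
  \]
  belongs to~\(\mathcal C_0\).  These representations generate
  \(\Rep_k(H)\), whence \(\mathcal C_0=\Rep_k(H)\).

  Parabolic induction maps the generators~\(Q_\rho\) for a Levi
  subgroup to those for~\(G\), together with their
  \(\sigma\)-structures.  It therefore preserves natural
  \(\sigma\)-structures, and it commutes with~\(\Tate^0\) by
  Lemma~\ref{lem:tate}(3).  The equivalence takes the component of
  \((L,\rho)\) to that of \((L^\sigma,\Tate^0\rho)\), so it matches the
  cuspidal representations on both sides.
\end{proof}

\begin{remark}
  The lifting of cuspidal representations and the decomposition into
  components are known when \(\ell\) is prime to the pro-order; see
  \cite{Vigneras,Banal}.  The idea behind
  Proposition~\ref{pro:cuspidal}, that a matrix algebra splitting off a
  permutation algebra has a matrix algebra as Brauer quotient, comes
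  from Dade's treatment of the Glauberman correspondence~\cite{Dade}.
  For split~\(\alg G\) and the component of the trivial representation,
  Theorem~\ref{the:equivalence} reflects the fact that the
  Iwahori--Hecke algebras with parameters \(q^\ell\) and~\(q\) coincide
  in characteristic~\(\ell\).  The theorem extends this coincidence to
  every component of every group, without computing a Hecke algebra.
\end{remark}

\section{Base change for complex representations}
\label{sec:complex}

Now \(E/F\) is good of any degree~\(n\), and representations are
complex unless we say otherwise.  We first treat \(\bar G\)
and~\(\bar H\), one prime factor of~\(n\) at a time.  Then we restore
the centre and pass to characters.

\subsection{A Glauberman correspondence}
\label{sec:glauberman}

\begin{theorem}
  \label{the:glauberman}
  There is a bijection \(\Pi\mapsto\Pi^\flat\) from the
  \(\sigma\)-invariant irreducible cuspidal representations
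  of~\(\bar G\) onto the irreducible cuspidal representations
  of~\(\bar H\) with the following property.  For a suitable
  \(\sigma\)-intertwiner~\(A\),
  \[
  \tr\bigl(\Pi(h)A\mid\Pi^K\bigr)
  =\tr\bigl(\Pi^\flat(h)\mid(\Pi^\flat)^{K\cap H}\bigr)
  \]
  for all \(h\) and~\(K\) as in~\eqref{eq:finite_level}.
\end{theorem}

\begin{proof}
  Let \(K'\) be a second \(\sigma\)-stable compact open pro-\(p\)
  subgroup.  The number
  \[
  t_\Pi(h,K,K')
  =\tr\bigl(\Pi(h)A\mid\Pi^K\bigr)\cdot\tr\bigl(A^{-1}\mid\Pi^{K'}\bigr)
  \]
  does not depend on the choice of~\(A\).  It is the trace of the
  operator \(\varphi\mapsto\Pi(h)A\varphi A^{-1}\) on
  \(\Hom(\Pi^{K'},\Pi^K)\).

  Let \(\ell\) be a prime factor of~\(n\), and put
  \(\tau=\sigma^{n/\ell}\).  Apply Section~\ref{sec:modular} to the
  extension \(E/E^\tau\).  Write \(\Pi=\tilde\rho\otimes\C\), let
  \(\rho_1\) be the Tate cohomology \(\Tate^0\rho\) with respect
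  to~\(\tau\), and put \(\Pi_1=\tilde\rho_1\otimes\C\).  By
  Proposition~\ref{pro:lifting} and Theorem~\ref{the:equivalence},
  \(\Pi\mapsto\Pi_1\) is a bijection from the \(\tau\)-invariant
  irreducible cuspidal representations of~\(\bar G\) onto the
  irreducible cuspidal representations of~\(\bar G^\tau\).  It commutes
  with~\(\sigma\), so it restricts to a bijection between the
  \(\sigma\)-invariant ones.  We claim that
  \begin{equation}
    \label{eq:step}
    t_\Pi(h,K,K')=t_{\Pi_1}(h,K^\tau,K'^\tau).
  \end{equation}

  Choose \(m\) prime to~\(n\) with \(h^m\in KZ\).  Let \(C\) be a
  cyclic group of order~\(mn\).  Let a generator~\(c\) act by the
  operators above on
  \[
  M=\Hom_\Witt(\tilde\rho^{K'},\tilde\rho^K),\qquad
  M_1=\Hom_\Witt(\tilde\rho_1^{K'^\tau},\tilde\rho_1^{K^\tau}).
  \]
  By~\eqref{eq:summand}, both are direct summands of permutation
  \(\Witt C\)-modules, in which \(c\) moves the double coset of~\(g\)
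  to that of \(h\sigma(g)\).  Write \(C=C_\ell\times C'\), where
  \(C_\ell\) is the Sylow \(\ell\)-subgroup.  By the Krull--Schmidt
  Theorem, \(M\) and~\(M_1\) are finite direct sums of modules
  \[
  M_{D,\psi}=\Witt[C_\ell/D]\otimes\psi ,
  \]
  where \(D\) is a subgroup of~\(C_\ell\) and \(\psi\) is a character
  of~\(C'\).  The reductions of these modules are indecomposable and
  pairwise non-isomorphic.

  The subgroup of order~\(\ell\) in~\(C\) acts on~\(M\) as
  \(\langle\tau\rangle\).  The Tate cohomology~\(\Tate^0\) of this
  subgroup kills the reduction of \(M_{D,\psi}\) if \(D=1\) and leaves
  it unchanged otherwise.  Proposition~\ref{pro:cuspidal}(3) gives an
  isomorphism \(\Tate^0(M/\ell M)\cong M_1/\ell M_1\).  It is
  \(C\)-equivariant because a \(\sigma\)-intertwiner for~\(\rho\)
  induces one for~\(\rho_1\).  So \(M_1\) is obtained from~\(M\) by
  deleting the summands with \(D=1\).  The trace of~\(c\) on those
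  summands is zero.  This proves~\eqref{eq:step}.

  Composing such steps, we get a bijection \(\Pi\mapsto\Pi^\flat\)
  with
  \[
  t_\Pi(h,K,K')
  =\tr\bigl(\Pi^\flat(h)\mid(\Pi^\flat)^{K\cap H}\bigr)\cdot
  \dim(\Pi^\flat)^{K'\cap H}.
  \]
  Fix \(K'\) with \((\Pi^\flat)^{K'\cap H}\neq0\).  The case \(h=1\),
  \(K=K'\) shows that \(\tr(A^{-1}\mid\Pi^{K'})\neq0\).  Rescale~\(A\)
  so that this trace equals \(\dim(\Pi^\flat)^{K'\cap H}\).
\end{proof}

\begin{lemma}
  \label{lem:independence}
  Let \(\pi\) and~\(\pi'\) be irreducible cuspidal representations
  of~\(\bar H\), and let \(a\in\C^\times\).  Assume that
  \[
  \tr\bigl(\pi'(h^n)\mid\pi'^{K\cap H}\bigr)
  =a\tr\bigl(\pi(h^n)\mid\pi^{K\cap H}\bigr)
  \]
  for all \(h\) and~\(K\) as in~\eqref{eq:finite_level}.  Then
  \(\pi\cong\pi'\).
\end{lemma}

\begin{proof}
  Let \(U\subseteq\bar H\) be a compact open subgroup.  It normalises
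  arbitrarily small \(\sigma\)-stable~\(K\), and \(h\mapsto h^n\) is a
  bijection on~\(U\).  So each irreducible representation of~\(U\)
  occurs in~\(\pi'\) with \(a\) times its multiplicity in~\(\pi\).
  Schneider and Stuhler \cite[II.3]{SS} give a finite resolution
  \(C_\bullet\to\pi\) by finite sums of representations compactly
  induced from finite-dimensional representations of compact open
  subgroups of~\(\bar H\).  These are projective, and so is~\(\pi\).
  Hence
  \begin{align*}
    \dim\Hom_{\bar H}(\pi,\pi')
    &=\sum_j(-1)^j\dim\Hom_{\bar H}(C_j,\pi')\\
    &=a\sum_j(-1)^j\dim\Hom_{\bar H}(C_j,\pi)=a\neq0.\qedhere
  \end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:base_change}, parts \textup{(1)} and \textup{(3)}]
  For irreducible cuspidal \(\pi\) and~\(\Pi\), write \(\pi\sim\Pi\)
  if~\eqref{eq:finite_level} holds for some~\(A\).  In that case,
  \begin{equation}
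    \label{eq:twist}
    \pi\otimes\chi\sim\Pi\otimes\chi^n
  \end{equation}
  for all unramified~\(\chi\).  Taking \(h\in Z\)
  in~\eqref{eq:finite_level} shows also that \(Z\) acts on~\(\Pi\) by
  the \(n\)th power of the character by which it acts on~\(\pi\).

  Choose an automorphism~\(\alpha\) of~\(\C\) with
  \(\alpha(\zeta)=\zeta^n\) for all roots of unity~\(\zeta\) of order
  prime to~\(n\).  Let \(\pi\) be trivial on~\(Z\).  The eigenvalues of
  \(\pi(h)\) on \(\pi^{K\cap H}\) are such roots of unity by
  Lemma~\ref{lem:structure}(3).  So the trace of~\(h\) in the conjugate
  representation \({}^\alpha\pi\) is the trace of~\(h^n\) in~\(\pi\).
  Thus \(\pi\sim\Pi\) if \(\Pi^\flat={}^\alpha\pi\).  By
  Theorem~\ref{the:glauberman}, the relation~\(\sim\) contains a
  bijection between the irreducible cuspidal representations
  of~\(\bar H\) and the \(\sigma\)-invariant ones of~\(\bar G\).  Any
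  two \(\sigma\)-intertwiners for~\(\Pi\) are proportional.  So by
  Lemma~\ref{lem:independence}, \(\Pi\) is related to at most one
  representation of~\(\bar H\).  Hence \(\sim\) is equal to that
  bijection on representations trivial on~\(Z\).

  Every irreducible representation becomes trivial on~\(Z\) after an
  unramified twist, and every unramified character is an \(n\)th power.
  So~\eqref{eq:twist} gives the existence and uniqueness of
  \(\BC(\pi)\) in general, the surjectivity of~\(\BC\), and
  \(\BC(\pi\otimes\eta)\cong\BC(\pi)\) for \(\eta^n=1\).  Conversely,
  let \(\BC(\pi)\cong\BC(\pi')\).  We may assume that \(\pi\) is
  trivial on~\(Z\).  Then \(Z\) acts on~\(\pi'\) by a character of
  order dividing~\(n\).  Since \([\Lambda_G:Z]\) is prime to~\(n\),
  this character extends to an unramified character~\(\eta\) with
  \(\eta^n=1\).  Now \(\pi'\otimes\eta^{-1}\) is trivial on~\(Z\) and
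  has the same base change as~\(\pi\).  Hence it is isomorphic
  to~\(\pi\).
\end{proof}

\subsection{The character identity}
\label{sec:shintani}

We view \(\Theta_{\Pi,A}\) as a distribution on the coset \(G\sigma\)
in \(G\rtimes\langle\sigma\rangle\).  It is invariant under conjugation
by~\(G\).  The norm of~\(\delta\) is \((\delta\sigma)^n\).  The
characters \(\Theta_\pi\) and \(\Theta_{\Pi,A}\) are locally constant
near regular semisimple elements and near elements with regular
semisimple norm, respectively; see~\cite{Clozel} in characteristic zero
and~\cite{HL} in general.  At such elements,
\begin{equation}
  \label{eq:values}
  \Theta_\pi(\gamma)=\tr\bigl(\pi(\gamma)\av{K\cap H}\bigr),\qquad
  \Theta_{\Pi,A}(\delta)=\tr\bigl(\Pi(\delta)A\av K\bigr)
\end{equation}
for all sufficiently small compact open subgroups \(K\subseteq G\).

\begin{proof}[Proof of Theorem~\ref{the:base_change}\textup{(2)}]
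  Let \(x=\delta\sigma\) be such that \(\gamma=x^n\) is regular
  semisimple.  Assume first that \(\gamma\) is not compact modulo the
  centre.  We adapt Deligne's argument~\cite{Deligne}.  By
  \cite[Lemma~1]{Willis}, there are arbitrarily small compact open
  subgroups \(K=K_-K_+\) of~\(G\), where \(K_\pm\) are closed subgroups
  with \(xK_-x^{-1}\subseteq K_-\) and \(x^{-1}K_+x\subseteq K_+\).
  Put \(X=\Pi(\delta)A\).  Writing \(\av K=\av{K_-}\av{K_+}\) gives
  \((\av KX\av K)^j=\av KX^j\av K\) for all \(j\ge1\).  Now \(X^{nj}\)
  is a scalar multiple of \(\Pi(\gamma^j)\), and
  \(\av K\Pi(\gamma^j)\av K=0\) for some~\(j\) because \(\Pi\) is
  cuspidal.  So \(\av KX\av K\) is nilpotent and
  \(\Theta_{\Pi,A}(\delta)=0\).  If \(\gamma\in H\), the same argument
  gives \(\Theta_\pi(\gamma)=0\).

  From now on, let \(\gamma\) be compact modulo the centre.  Assume
  that \(\delta\in\alg T(E)\).  By Lemma~\ref{lem:structure}(1),
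  \(\delta^n\) and~\(\gamma\) agree modulo the maximal compact subgroup
  of \(\alg T(E)\).  So \(\delta\) lies in the maximal compact subgroup
  of \(\alg T(E)/Z\), whose pro-order is prime to~\(n\).  Hence \(x\)
  is \(\alg T(E)\)-conjugate to \(h\sigma\) with \(h\in\alg T(F)\), and
  then \(h^n=\gamma\).  Equations \eqref{eq:finite_level}
  and~\eqref{eq:values} give
  \[
  \Theta_{\Pi,A}(\delta)=\Theta_{\Pi,A}(h)=\Theta_\pi(\gamma).
  \]

  Finally, let \(\delta\in G\) be arbitrary.  Then \(x\) fixes a point
  of the reduced building.  After conjugation, this point lies in the
  apartment of~\(\alg S\), so it is fixed by \(\sigma\)
  and~\(\delta\).  Its stabiliser in~\(\bar G\) is compact.  Hence
  \(x\) is conjugate to \(h\sigma\) with \(h\in H\) compact modulo the
  centre.  The regular semisimple element~\(h^n\) lies in a maximal
  \(F\)-torus.  So does~\(h\), because \(h\) and~\(h^n\) generate the
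  same closed subgroup of~\(\bar H\).  This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bernstein}]
  By uniqueness, base change for Levi subgroups commutes with
  conjugation by~\(H\).  By~\eqref{eq:twist}, it is compatible with the
  isogeny \(\chi\mapsto\chi^n\) between the tori of unramified
  characters.  So it maps each component of the Bernstein variety
  of~\(H\) onto a component for~\(G\) by a finite morphism.  The two
  groups have the same relative Weyl group.  Hence
  Theorem~\ref{the:base_change}(3) shows that the map on components is
  injective, and together with Lemma~\ref{lem:inertial} it shows that
  the image consists of the \(\sigma\)-stable components.  The
  Bernstein centre is the ring of regular functions on the Bernstein
  variety~\cite{Bernstein}, which gives the homomorphism.

  Let \(\alg T\), \(\delta\) and~\(\gamma\) be as
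  in~\eqref{eq:shintani}.  The twisted character of a normalised
  induced representation at~\(\delta\) is a sum over the fixed points
  of \(\delta\sigma\) in the flag variety (see \cite{Clozel,HL}).  Each
  term is the twisted character of the inducing representation, times
  the square root of the modulus character, divided by the Jacobian at
  the fixed point.  The same holds for~\(\gamma\) and the ordinary
  character.  A parabolic \(E\)-subgroup fixed by \(\delta\sigma\)
  contains~\(\gamma\) and hence~\(\alg T\).  It is then given by an
  \(E\)-rational cocharacter of~\(\alg T\), so it is defined over~\(F\)
  by Lemma~\ref{lem:structure}(1).  Thus both sums run over the
  parabolic \(F\)-subgroups of the given type that contain~\(\alg T\).
  The inducing characters agree by Theorem~\ref{the:base_change}(2).
  The other factors agree because
  \begin{gather*}
    \lvert\det\nolimits_F(\delta\mid V\otimes_FE)\rvert
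    =\lvert\det\nolimits_F(\gamma\mid V)\rvert,\\
    \det\nolimits_F\bigl(1-(\delta\sigma)^{\pm1}\mid V\otimes_FE\bigr)
    =\det\nolimits_F(1-\gamma^{\pm1}\mid V)
  \end{gather*}
  for every algebraic representation~\(V\) of~\(\alg T\) over~\(F\).
\end{proof}

\begin{remark}
  Bushnell and Henniart~\cite{BH} use the Glauberman correspondence for
  finite groups to describe tame base change for certain cuspidal
  representations of general linear groups.  They apply it to the types
  from which these representations are compactly induced.  For general
  groups, compact induction of all cuspidal representations is stated
  as a conjecture in~\cite{JW}.  The argument above does not need it:
  \eqref{eq:summand} supplies the permutation modules that a type would
  provide.
\end{remark}

\end{document}
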